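# Effective diffusivity of quasi-periodic three-wave flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** The effective diffusivity of a steady incompressible flow measures how fast it spreads a weakly diffusing dye. We compute its order of magnitude, as the molecular diffusivity $\nu$ tends to $0$, for a family of quasi-periodic planar Euler flows made of three plane waves. The answer is given by a multidimensional continued fraction algorithm. As applications, we show that every power law $\nu^\alpha$ with $0<\alpha\le 1/3$ occurs, and that under a Diophantine condition the determinant of the effective diffusivity has order $\nu^{2/3}$ in the chaotic regime.

## 1. Introduction, main results

### Effective diffusivity

A bounded smooth function $H$ on the plane generates a steady incompressible flow with velocity $J\nabla H$, where $J$ is the rotation by $\pi/2$. A dye with molecular diffusivity $\nu>0$ carried by this flow obeys the equation
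$$\partial_t\Theta=\operatorname{div}\big((\nu+HJ)\nabla\Theta\big).$$
Seen from far away, the dye spreads as in a fluid at rest, but with a diffusivity which can be much larger than $\nu$.

We are concerned with quasi-periodic stream functions. They have the form $H(X)=F(x^0+(k_j\cdot X)_j)$, where $F$ is smooth on $\mathbb T^N=\mathbb R^N/\mathbb Z^N$ and $k_1,\dots,k_N\in\mathbb R^2$ are independent over $\mathbb Q$. For a function $f$ on $\mathbb T^N$, write $\nabla f=\sum_j k_j\partial_jf$. Let $\mathcal P$ be the closure in $L^2(\mathbb T^N,\mathbb R^2)$ of the gradients of smooth functions.

**Definition 1.1.** For $\xi\in\mathbb R^2$, let $E_\xi$ be the unique element of $\xi+\mathcal P$ such that $(\nu+FJ)E_\xi$ is orthogonal to $\mathcal P$. The *effective diffusivity* is the quadratic form $D_\nu(\xi)=\nu\|E_\xi\|_{L^2}^2$. Its eigenvalues are denoted by $D_\nu^+\ge D_\nu^-$.

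The field $E_\xi$ exists by the Lax–Milgram lemma. By homogenization theory [JKO, Os], the displacement of a dye particle, paired with $\xi$, is asymptotically Gaussian with variance $2tD_\nu(\xi)$. One always has
$$\nu\le D^-_\nu\le D_\nu^+\le \nu+\|F\|_{L^2}^2/\nu. \tag{1.1}$$
The problem of convection-enhanced diffusion is to locate $D_\nu^\pm$ between these bounds when $\nu\to0$.

For periodic flows, this is well understood through the works of Childress [Ch] (the law $\nu^{1/2}$ for cellular flows, by a boundary layer argument), Fannjiang–Papanicolaou [FP1] (variational proofs, and the orders $\nu^{-1}$ and $\nu$ along and across open channels) and Koralov [Ko] (exact asymptotics for general cells). Without periodicity, closed streamlines of all sizes may contribute. For random flows, Isichenko and Kalda predicted the universal law $\nu^{3/13}$, see [Is]. It was derived in [FP2] from hypotheses on continuum percolation.

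For quasi-periodic flows, describing the streamlines is already a difficult question, known as Novikov's problem [DMN]. With three frequencies, the open streamlines which survive perturbations stay in straight strips, but Dynnikov discovered a *chaotic* regime in which they wander through the plane. It was studied notably by De Leo–Dynnikov [DD] (a polyhedral family whose chaotic parameters form the Rauzy gasket) and Avila–Hubert–Skripchenko [AHS] (the escape rate of these lines, without molecular diffusion). To our knowledge, the order of $D_\nu$ was not known for any flow in this regime. In particular, it was not known whether the regime has an exponent of its own, like $1/2$ or $3/13$.

This article answers these questions for an explicit family of trigonometric polynomials. The eigenvalues of $D_\nu$ have no universal exponent, but their product does, under a mild Diophantine condition.

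### Three-wave flows

A *triangle* is a vector $b\in(0,\infty)^3$ satisfying the strict triangle inequalities. We always assume that $b$ is not proportional to an integer vector.

**Definition 1.2.** Let $b$ be a triangle, and let $k_1,k_2,k_3$ span $\mathbb R^2$ and satisfy $\sum b_jk_j=0$. The associated *three-wave flow* has stream function
$$H(X)=\sum_{j=1}^3b_j\sin 2\pi(k_j\cdot X+x_j^0),\qquad\text{that is,}\qquad F(x)=\sum_{j=1}^3 b_j\sin 2\pi x_j .$$

The natural choice is to draw a triangle with side lengths $b_j$ and to take for $k_j$ the unit vectors along its oriented sides. Then $\Delta H=-4\pi^2H$, so the flow is a steady solution of the Euler equations. For $\xi\in\mathbb R^2$, we write $\hat\xi$ for the unique vector in $b^\perp\subset\mathbb R^3$ with $\sum\hat\xi_jk_j=\xi$.

The behavior of $D_\nu$ is governed by the *fully subtractive algorithm*. Start from $b^{(0)}=b$. Given $b^{(n)}$, let $i_n$ be the index of a shortest side, and subtract this side from the other two. If the result is a triangle, call it $b^{(n+1)}$. Otherwise, the algorithm *stops*. The sequence $(i_n)$ is the *expansion* of $b$. The triangles with infinite expansion have measure zero [MN]. They form a copy of the Rauzy gasket [AS], with its boundary segments removed.

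Let $\omega_n$ be half the perimeter of $b^{(n)}$. Let $S_i\in SL_3(\mathbb Z)$ be the matrix which adds the $i$-th coordinate to the other two, and set
$$M_n=S_{i_0}\cdots S_{i_{n-1}},\qquad\text{so that}\qquad b=M_nb^{(n)}.$$
Call a word *complete* if it contains the three letters $1,2,3$. An infinite expansion contains each letter infinitely often (Lemma 3.1). For large $n$, we may therefore define $g_n$ as the length of the shortest suffix of $i_0\cdots i_{n-1}$ which is a concatenation of three complete words. The triangle has *bounded type* if $(g_n)$ is bounded.

Our main result is the following.

**Theorem 1.3.** *Consider a three-wave flow whose triangle has an infinite expansion. There is $C>1$ with the following property. For small $\nu$, let $n$ be the first integer with $\omega_n\le\nu^{1/3}$, and write $A\approx B$ when $C^{-g_n}\le A/B\le C^{g_n}$. Then, for all $\xi\neq0$,*
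$$D_\nu(\xi)\approx\nu^{2/3}\,|M_n^{-1}\hat\xi|^2. \tag{1.2}$$
*Moreover, if $\sigma_1\ge\sigma_2\ge\sigma_3$ are the singular values of $M_n$, then*
$$\nu\approx\sigma_1^{-3},\qquad D_\nu^+\approx\sigma_2^2,\qquad D_\nu^-\approx\sigma_3^2,\qquad \det D_\nu\approx\nu^{2/3}. \tag{1.3}$$

For triangles of bounded type, these estimates hold up to constant factors, a relation that we denote by $\asymp$. When the algorithm stops, the behavior is entirely different: both bounds in (1.1) are attained.

**Theorem 1.4.** *If $b_1,b_2,b_3$ are independent over $\mathbb Q$ and the algorithm stops, then $D_\nu^+\asymp\nu^{-1}$ and $D_\nu^-\asymp\nu$ as $\nu\to0$.*

Together, the two theorems apply to all triangles with rationally independent sides. However, Theorem 1.3 does not determine the exponents at scales where $g_n$ is comparable to $|\log\nu|$ or larger. We also do not treat general stream functions with three frequencies.

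### Outline of the argument

Let us first give a heuristic, along the lines of [Ch, Is]. Transport takes place in a thin layer $\{|H|\le\delta\}$, which is a network of channels meeting near saddle points. If the channels have length $L$, diffusion carries the dye across a channel during one passage when $\delta^2=\nu L$. For our flows, $L$ turns out to be of order $1/\delta$, whence $\delta=\nu^{1/3}$. The displacements between consecutive junctions are comparable to the rows of $M_n^{-1}$. A particle spends a proportion $\delta$ of its time in the layer, where it makes one such step in time $L$. This suggests (1.2).

The proof replaces this picture by variational inequalities. We look for a function $U$ of average slope $\xi$ which is locally constant outside the layer, and whose gradient is almost parallel to $\nabla H$. Such an approximate first integral bounds $D_\nu$ from above in the direction $\xi$, and from below in the transverse directions. The two bounds match because $\det M_n=1$.

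To construct $U$, we use the relation $\sum b_jk_j=0$. It provides a periodic triangulation of the plane, along whose edges $H$ can be analyzed exactly. The signs of $H$ at the vertices form a quasi-periodic percolation configuration, which the algorithm renormalizes in two ways. Inducing on the interfaces shows that the channels are long. Collapsing the clusters gives the values of $U$ outside the layer.

### Which exponents occur

Let $\beta>1$ satisfy $\beta^3=\beta^2+\beta+1$, and take $b_j=1-\beta^{-j}$. Its expansion is $123123\cdots$, and $b^{(3)}=\beta^{-3}b$. Hence the eigenvalues of the integer matrix $T=S_1S_2S_3$ are $\beta^3$ and its two complex Galois conjugates, which have modulus $\beta^{-3/2}$. It follows that $\sigma_2\asymp\sigma_3$, and Theorem 1.3 gives
$$D_\nu^+\asymp D_\nu^-\asymp\nu^{1/3}. \tag{1.4}$$
Other expansions split the determinant unequally between the two directions.

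**Theorem 1.5.** *For every $\alpha\in(0,1/3]$, there is a triangle of bounded type whose three-wave flows satisfy $D_\nu^+\asymp\nu^\alpha$ and $D_\nu^-\asymp\nu^{2/3-\alpha}$ as $\nu\to0$.*

Thus steady Euler flows with only three Fourier modes already realize a continuum of laws. For random expansions, the laws are expressed by Lyapunov exponents.

**Theorem 1.6.** *Let $\mathbb P$ be an ergodic shift-invariant probability measure on $\{1,2,3\}^{\mathbb N}$ giving positive mass to each letter. Let $\gamma_1\ge\gamma_2\ge\gamma_3$ be the Lyapunov exponents of $(M_n)$. Then $\gamma_1>0$, and almost every sequence is the expansion of a triangle for which*
$$D_\nu^+=\nu^{-\frac{2\gamma_2}{3\gamma_1}+o(1)},\qquad D_\nu^-=\nu^{-\frac{2\gamma_3}{3\gamma_1}+o(1)},\qquad\det D_\nu=\nu^{\frac23+o(1)}.$$

### Plan of the paper

Section 2 contains the variational inequalities. Section 3 describes the triangulation and its two renormalizations. Theorem 1.3 is proved in Section 4, and Theorems 1.5 and 1.6 are deduced from it in Section 5. Section 6 proves Theorem 1.4.

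Throughout, $\mathbf 1=(1,1,1)$ and $(e_j)$ is the canonical basis of $\mathbb R^3$. Constants $c,C>0$ may change from line to line. They may depend on the flow, but not on $n$ or $\nu$.

## 2. Two variational inequalities

In this section, norms and scalar products are those of $L^2(\mathbb T^3)$. An integration by parts shows that the space $\mathbb R^2$ of constant fields, $\mathcal P$ and $J\mathcal P$ are mutually orthogonal.

The operator $\nabla$ differentiates along the planes $P_z=\{x\in\mathbb R^3: b\cdot x=z\}$. Each of them is a copy of the physical plane, through $X\mapsto x^0+(k_j\cdot X)_j$. Let $\mathcal L$ be the algebra of bounded measurable functions on $\mathbb T^3$ which are Lipschitz along almost every $P_z$, with a uniform constant. Convolving with a smooth kernel shows that $\nabla f\in\mathcal P$ for all $f\in\mathcal L$.

The next lemma is a form of the direct and dual variational principles of Fannjiang–Papanicolaou [FP1]. It is arranged so that the same test functions serve in both.

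**Lemma 2.1.** *Let $\xi\in\mathbb R^2$ and $f,\phi\in\mathcal L$. Set $\tau=\xi+\nabla f-\phi\nabla F$. Then*
$$D_\nu(\xi)\le\nu\|\tau+2\phi\nabla F+F\nabla\phi\|^2+\nu^{-1}\|F\tau\|^2, \tag{2.1}$$
*and, for all $\zeta\in\mathbb R^2$,*
$$(J\zeta\cdot\xi)^2\le 2D_\nu(\zeta)\big(\nu^{-1}\|\tau\|^2+\nu\|\nabla\phi\|^2\big). \tag{2.2}$$

*Proof.* Let $G=\xi+\nabla(f+F\phi)=\tau+2\phi\nabla F+F\nabla\phi$. Then $FG=F\tau+\nabla(F^2\phi)$, and $W=E_\xi-G$ belongs to $\mathcal P$. We use successively the definition of $E_\xi$, the identity $JW\cdot W=0$ and the orthogonality of $\mathcal P$ and $J\mathcal P$:
$$\nu\langle E_\xi,W\rangle=-\langle FJE_\xi,W\rangle=\langle FG,JW\rangle=\langle F\tau,JW\rangle .$$
Therefore
$$\nu\|E_\xi\|^2=\nu\|G\|^2+2\langle F\tau,JW\rangle-\nu\|W\|^2\le\nu\|G\|^2+\nu^{-1}\|F\tau\|^2,$$
which is (2.1). For (2.2), write $\xi+\nabla f=\tau+\nabla(F\phi)-F\nabla\phi$. Since $JE_\zeta$ is orthogonal to $\mathcal P$, we get
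$$J\zeta\cdot\xi=\langle JE_\zeta,\xi+\nabla f\rangle=\langle JE_\zeta,\tau\rangle-\langle FJE_\zeta,\nabla\phi\rangle=\langle JE_\zeta,\tau\rangle+\nu\langle E_\zeta,\nabla\phi\rangle .$$
We conclude with the Cauchy–Schwarz inequality. ∎

Taking $f=\phi=0$ gives the upper bound in (1.1). The lower bound holds because $E_\xi$ has average $\xi$.

## 3. The geometry of three-wave flows

### 3.1. The algorithm

Write $\omega=\omega_0$ and $a_j=\omega-b_j>0$. Then $a_1+a_2+a_3=\omega$, and $b_i=a_j+a_l$ whenever $\{i,j,l\}=\{1,2,3\}$. Define $a^{(n)}$ from $b^{(n)}$ in the same way. Let $e_j^{(n)}\in\mathbb Z^3$ be the rows of $M_n^{-1}$, and let $u^{(n)}=M_n^{\mathsf T}\mathbf 1$. Then
$$b\cdot e_j^{(n)}=b_j^{(n)},\qquad u^{(n)}\cdot b^{(n)}=2\omega. \tag{3.1}$$
The step with $i=i_n$ is possible exactly when $a_i^{(n)}>b_i^{(n)}$, or equivalently $a_i^{(n)}>\omega_n/2$. Its effect is
$$\omega_{n+1}=\omega_n-b_i^{(n)}=a_i^{(n)},\qquad a_i^{(n+1)}=a_i^{(n)}-b_i^{(n)},\qquad u_i^{(n+1)}=|u^{(n)}|_1, \tag{3.2}$$
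and $e_j^{(n+1)}=e_j^{(n)}-e_i^{(n)}$ for $j\ne i$. The other $a_j$, $u_j$, $e_j$ are unchanged. Note that $|u^{(n)}|_1$ is the sum of the entries of the nonnegative matrix $M_n$, so it is comparable to $\|M_n\|$.

**Lemma 3.1.** *An infinite sequence is the expansion of a triangle if and only if it contains each letter infinitely often. In this case $\omega_n\to0$, and for large $n$*
$$\omega/\omega_n\le|u^{(n)}|_1\le 2^{g_n}\omega/\omega_n. \tag{3.3}$$
*Moreover, there is $n'\in[n-g_n,n]$ such that*
$$\min_j a_j^{(n')}\ge3\omega_n,\qquad \min_ju_j^{(n')}\ge\max\big(3,\;2^{-g_n}\omega/\omega_n\big). \tag{3.4}$$

*Proof.* If a letter $j$ no longer occurs after some time, then $a_j^{(m)}$ is eventually constant. Each step then decreases $\omega_m$ by at least this constant, which cannot go on forever.

Conversely, take a sequence containing each letter infinitely often. The closed cones $S_{i_0}^{\mathsf T}\cdots S_{i_{n-1}}^{\mathsf T}[0,\infty)^3$ are nested, so they share a nonzero vector $a$. The vectors defined by $a^{(0)}=a$ and $a^{(n)}=S_{i_n}^{\mathsf T}a^{(n+1)}$ are nonnegative and nonzero. They are even positive, since $a_j^{(n)}\ge|a^{(m+1)}|_1$ when $m\ge n$ and $i_m=j$. They define triangles with the required expansion.

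If the word $i_m\cdots i_{m'-1}$ is complete, then (3.2) gives
$$\min_ja_j^{(m)}\ge\omega_{m'},\qquad\min_ju_j^{(m')}\ge|u^{(m)}|_1. \tag{3.5}$$
In particular $\omega_m\ge3\omega_{m'}$, so $\omega_n\to0$. (This also shows that a triangle with infinite expansion is never proportional to an integer vector.)

Let $n''=n-g_n<n'<n^*<n$ delimit the three complete words in the definition of $g_n$. By (3.1), we have $|u^{(m)}|_1\ge\omega/\omega_m$ for all $m$. As $\omega_{n''}\le2^{g_n}\omega_n$, the inequalities (3.4) follow from (3.5). Finally, $b_j^{(n^*)}\ge2\omega_n$ by (3.5), so $|u^{(n^*)}|_1\le\omega/\omega_n$ by (3.1). Each step at most doubles $|u|_1$, which proves (3.3). ∎

### 3.2. A triangulation of the planes

Let $\Gamma=\mathbb Za_1+\mathbb Za_2+\mathbb Za_3$. We only consider planes $P_z$ with $z\notin\Gamma$, which rules out the equality cases below. For $q\in\mathbb Z^3$, set
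$$y(q)=z+b\cdot q,\qquad v_q=\frac{y(q)}{2\omega}\mathbf 1-q\in P_z .$$
The point $v_q$ only depends on $q$ modulo $\mathbf 1$. These points are called *sites*. They form an affine copy of the triangular lattice, whose *edges of type $j$* are the segments $[v_q,v_{q+e_j}]$. Each face has one edge of each type.

The *height* of $v_q$ is $y(q)$ modulo $2\omega$. A site is *positive* if its height is in $(0,\omega)$, and *negative* if its height is in $(-\omega,0)$. Its *depth* $d(v)$ is the distance from its height to $\omega\mathbb Z$. Since $F(v_q)=2\omega\sin(\pi y(q)/\omega)$, the sign of a site is the sign of $F$, and
$$4d(v)\le|F(v)|\le2\pi d(v). \tag{3.6}$$
An edge is *mixed* if its endpoints have opposite signs.

The special choice of amplitudes in Definition 1.2 is used through the next lemma.

**Lemma 3.2.** *Along a mixed edge, $F$ is monotone. Along an edge whose endpoints $v,v'$ have the same sign, $F$ has this sign and $|F|\ge4\min(d(v),d(v'))$.*

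*Proof.* Parametrize $[v_q,v_{q+e_j}]$ affinely by $t\in[0,1]$. With $y=y(q)$ and $\vartheta=(y+tb_j)/(2\omega)$, we have
$$F=(2\omega-b_j)\sin2\pi\vartheta+b_j\sin2\pi(\vartheta-t).$$
Differentiating,
$$\frac{dF}{dt}=-\frac{2\pi b_j(2\omega-b_j)}{\omega}\,\sin(\pi t)\,\sin\frac{\pi(y-ta_j)}\omega .$$
Adding $\omega$ to $y$ changes $F$ into $-F$, so we may assume $0<y<\omega$. If $y>a_j$, the edge is mixed and $F$ decreases. If $y<a_j$, both endpoints are positive and $F$ is minimal at $t=y/a_j$. Its value there is $2a_j\sin(\pi y/a_j)\ge4\min(y,a_j-y)$. The depths of the endpoints are at most $y$ and $a_j-y$ respectively. ∎

The heights of the vertices of a face cut the circle $\mathbb R/2\omega\mathbb Z$ into arcs of lengths $b_1,b_2,b_3$, all smaller than $\omega$. So both signs occur in each face. We call *base* its only non-mixed edge, and *apex* the opposite vertex.

Choose an endpoint of the base. After applying one of the four isometries of the circle which preserve $\{0,\omega\}$, the heights of this endpoint, of the other endpoint and of the apex are
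$$s,\qquad s+b_l,\qquad s-b_i,\qquad\text{with } 0<s<a_l. \tag{3.7}$$
This isometry is unique. Here $l$ is the type of the base, and $i$ is the type of the edge from the chosen endpoint to the apex.

Let $\underline a=\min_j a_j$. If $j$ is the third type, then $-\omega+a_i<s-b_i<-a_j$. Hence *an apex has depth larger than $\underline a$*. A site of depth less than $\underline a$ is therefore never an apex, and so *the signs of its six neighbors alternate*. Finally, *two sites of depth less than $\underline a/2$ are never adjacent*, since each $b_j$ is at distance at least $\underline a$ from $\omega\mathbb Z$.

### 3.3. Corridors

Every face has two mixed edges. Crossing them arranges the faces into disjoint chains, cyclic or bi-infinite, which we call *corridors*.

Orient a corridor. In each of its faces, call *front* the endpoint of the base on the exit edge, and *rear* the endpoint of the base on the entrance edge. The *state* of the face is the triple $(l,j,s)$, where $l$ is the type of the base, $j$ is the type of the entrance edge, and $s$ is given by (3.7) with the front as chosen endpoint. It belongs to $Y_0$, where
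$$Y_n=\{(l,j,s): l\ne j,\ 0<s<a_l^{(n)},\ s\notin\Gamma\}.$$
These sets decrease with $n$. Writing $i$ for the third type, define $R_n:Y_n\to Y_n$ by
$$R_n(l,j,s)=\begin{cases}(l,\,i,\,s-a_j^{(n)})&\text{if } s>a_j^{(n)},\\[2pt] (j,\,i,\,a_j^{(n)}-s)&\text{if } s<a_j^{(n)}.\end{cases}$$

**Lemma 3.3.** *The state of the next face in the corridor is $R_0(l,j,s)$.*

*Proof.* The next face is entered through an edge of type $i$. Its front is its new vertex, which completes the old face into a parallelogram. In the normalization (3.7), this vertex has height
$$s+(s-b_i)-(s+b_l)=s-a_j-\omega .$$
If $s>a_j$, it is negative. The new base then joins it to the old apex and has type $l$, and the translation by $\omega$ restores the form (3.7). If $s<a_j$, it is positive. The new base then joins it to the old front and has type $j$, and the reflection $y\mapsto\omega-y$ restores (3.7). ∎

The map $R_0$ is a version of the flipped interval exchanges of triangle tiling billiards [BDFI, HP], which are closely related to the Arnoux–Rauzy maps [AR]. That these systems are renormalized by the fully subtractive algorithm is known [AR, PR]. We need the return times, so we give a direct proof.

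**Lemma 3.4.** *Assume that $b^{(n)}$ is defined. Every forward orbit of $R_0$ meets $Y_n$. The first return map to $Y_n$ is $R_n$, and the return time of $(l,j,s)$ is $u_j^{(n)}$.*

*Proof.* We argue by induction, the case $n=0$ being trivial. Assume for instance $i_n=1$. Write $a_j$ for $a_j^{(n)}$, and $a_1'=a_1-a_2-a_3$.

A point of $Y_n\setminus Y_{n+1}$ has the form $(1,j,s)$. Within two applications of $R_n$, either its first coordinate changes, or $s$ decreases by $a_2+a_3$. In both cases it enters $Y_{n+1}$.

Now take $(l,j,s)\in Y_{n+1}$. If $j\ne1$, its images under $R_n$ and $R_{n+1}$ coincide, and the return time remains $u_j^{(n)}$. If $j=1$, say $l=2$, its successive images under $R_n$ are
$$(2,1,s)\mapsto(1,3,a_1-s)\mapsto(1,2,a_1-a_3-s)\mapsto\begin{cases}(2,3,s-a_1')&\text{if } s>a_1',\\ (1,3,a_1'-s)&\text{if } s<a_1'.\end{cases}$$
As $s<a_2$, the two intermediate points are outside $Y_{n+1}$. The last point is $R_{n+1}(2,1,s)$. The total time is $u_1^{(n)}+u_3^{(n)}+u_2^{(n)}=u_1^{(n+1)}$. ∎

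**Corollary 3.5.** *If the expansion is infinite, every corridor is bi-infinite, and meets sites of arbitrarily small depth in both directions.*

*Proof.* For either orientation, the states along the corridor enter every $Y_n$. As $\omega_n\to0$, their coordinate $s$ takes arbitrarily small positive values. ∎

### 3.4. Collapsing the clusters

Each site can be written uniquely as $v_q$ with $|y(q)|<\omega$. We call this $q$ its *label*. Two sites of the same sign are adjacent exactly when their labels differ by some $\pm e_j$.

The positive labels thus form a discrete plane of thickness $\omega$. We will use the reduction behind the connectivity criteria for circle percolation [MN] and for discrete planes [JT, BJJP], keeping track of the displacements.

For a positive label $q$, set $r_0q=q$ and
$$r_{m+1}q=\begin{cases}r_mq&\text{if } y(r_mq)<\omega_{m+1},\\[2pt] r_mq-e_{i_m}^{(m)}&\text{otherwise.}\end{cases}$$
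Since $\omega_m-\omega_{m+1}=b^{(m)}_{i_m}<\omega_{m+1}$, an induction gives $0<y(r_mq)<\omega_m$. For a negative label we proceed symmetrically, adding $e_{i_m}^{(m)}$ when $y(r_mq)<-\omega_{m+1}$. The map $x\mapsto-x$ exchanges the two signs, so each statement below has a symmetric counterpart.

For fixed $n$, the vector $r_nq-q$ is bounded. In particular, the fibers of $r_n$ are finite.

**Lemma 3.6.** *Let $q$ and $q+e_j$ be positive labels. Then one of the following holds:*

- *$r_n(q+e_j)=r_nq$, and we say that the edge is* collapsed;
- *$r_nq=q$ and $r_n(q+e_j)=q+e_j^{(n)}$, and in particular $0<y(q)<\omega_n$.*

*Proof.* Assume that the second case holds at step $m$, and write $i=i_m$. As $y(q)+b_j^{(m)}<\omega_m$, we have $y(q)<a_j^{(m)}\le\omega_{m+1}$. So $q$ does not move. If $j\neq i$, then $y(q+e_j^{(m)})>b_j^{(m)}>\omega_{m+1}$, and this point moves to $q+e_j^{(m+1)}$. If $j=i$, it either moves to $q$ or stays at $q+e_i^{(m+1)}$. ∎

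**Lemma 3.7.** *Let $v$ be a negative site of depth $s<\min_ja_j^{(n)}$. Consider the images under $r_n$ of the labels of its three positive neighbors.*

1. *If $v$ has height $-s$ and label $q$, they are the points $q+e_j^{(n)}$, at which $y=b_j^{(n)}-s$.*
2. *If $v$ has height $\omega+s$, they are the points $q^*-e_j^{(n)}$ for some $q^*\in\mathbb Z^3$, and there $y=a_j^{(n)}+s$.*

*Proof.* Both statements hold at step $0$. Let us pass from $m$ to $m+1\le n$, with $i=i_m$. We have $s<a_j^{(m)}$ for all $j$.

In the first case, $b_j^{(m)}-s$ exceeds $\omega_{m+1}=a_i^{(m)}$ exactly when $j\ne i$. These two points move to $q+e_j^{(m+1)}$, and the third one stays. In the second case, $a_j^{(m)}+s$ exceeds $a_i^{(m)}$ exactly when $j=i$. The statement then persists with $q^*$ replaced by $q^*-e_i^{(m)}$. ∎

## 4. The effective diffusivity for infinite expansions

In this section the expansion is infinite. The main step towards Theorem 1.3 is the construction of approximate first integrals.

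**Proposition 4.1.** *Let $n$ be large, $\delta=\omega_n$ and $\xi\in\mathbb R^2$. There are $f,\phi\in\mathcal L$ such that $\phi$ and $\tau=\xi+\nabla f-\phi\nabla F$ vanish where $|F|>8\delta$, and satisfy almost everywhere*
$$|\tau|\le K\delta,\qquad|\phi|\le K\delta^{-1},\qquad|\nabla\phi|\le K\delta^{-2},$$
*where $K=C^{g_n}|M_n^{-1}\hat\xi|$ and $C$ does not depend on $n$ or $\xi$.*

*Proof of Theorem 1.3 assuming Proposition 4.1.* By the choice of $n$, we have $\delta^3\le\nu\le8\delta^3$. The critical values $\pm b_1\pm b_2\pm b_3$ of $F$ on $\mathbb T^3$ are nonzero, so the set $\{|F|\le8\delta\}$ has volume at most $C\delta$. Lemma 2.1 therefore gives
$$D_\nu(\xi)\le CK^2\big(\nu\delta^{-1}+\nu^{-1}\delta^5\big)\le CK^2\delta^2$$
and
$$(J\zeta\cdot\xi)^2\le CK^2\big(\nu^{-1}\delta^3+\nu\delta^{-3}\big)D_\nu(\zeta)\le CK^2D_\nu(\zeta).$$
Let $Q(\xi)=|M_n^{-1}\hat\xi|^2$. Like any positive definite form in dimension two, it satisfies
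$$\sup_{\xi\neq0}\frac{(J\zeta\cdot\xi)^2}{Q(\xi)}=\frac{Q(\zeta)}{\det Q}.$$
We obtain
$$C^{-g_n}\,Q/\det Q\le D_\nu\le C^{g_n}\delta^2Q. \tag{4.1}$$

As $\det M_n=1$, we have $M_n^{-1}x\times M_n^{-1}x'=M_n^{\mathsf T}(x\times x')$ for all $x,x'\in\mathbb R^3$. Applying this to a basis of $b^\perp$, we see that $\det Q$ is a fixed positive multiple of $|M_n^{\mathsf T}b|^2$. Since $b$ is positive and $M_n$ is nonnegative, $\det Q\asymp\sigma_1^2$. Moreover, $\sigma_1\approx\delta^{-1}$ by (3.3). The two sides of (4.1) thus match, and (1.2) follows.

We have $|M_n^{-1}b|=|b^{(n)}|\le|b|$, and $\det Q$ is bounded below. Hence the largest eigenvalue of $Q$ is comparable to $\|M_n^{-1}\|^2=\sigma_3^{-2}$, and the smallest one to $\sigma_1^2\sigma_3^2$. Multiplying by $\delta^2\approx\sigma_1^{-2}$ and using $\sigma_1\sigma_2\sigma_3=1$ gives (1.3). ∎

The rest of the section proves Proposition 4.1. We assume $\delta<\underline a/4$ and take $n'$ as in Lemma 3.1. Set
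$$\underline u=\min_ju_j^{(n')},\qquad\Lambda=\sum_{m=n'}^n|M_m^{-1}\hat\xi| .$$
By (3.4) and the relation $M_m^{-1}=S_{i_m}M_{m+1}^{-1}$,
$$\underline u\ge3,\qquad 1/\underline u\le C^{g_n}\delta,\qquad\Lambda\le C^{g_n}|M_n^{-1}\hat\xi|. \tag{4.2}$$

### 4.1. Values at the sites

For a site $v$ with label $q$, define $p(v)=-\hat\xi\cdot r_nq$.

**Lemma 4.2.** *Adjacent sites $v,v'$ satisfy $|p(v)-p(v')|\le3\Lambda$. If they have the same sign and both have depth larger than $\delta$, then $p(v)=p(v')$.*

*Proof.* Note that $\hat\xi\cdot e_j^{(m)}$ is the $j$-th coordinate of $M_m^{-1}\hat\xi$. For sites of the same sign, both claims therefore follow from Lemma 3.6, with the bound $\Lambda$.

Consider now a mixed edge, and follow its corridor in one direction. Crossing a face with collapsed base does not change the values of $p$ at the positive and negative endpoints of the current edge. The bases cannot all be collapsed, since the corridor is infinite and the fibers of $r_n$ are finite. It is thus enough to treat the entrance edge of a face whose base is not collapsed.

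Assume for instance that this base is negative. By Lemma 3.6, one of its endpoints $w$ has a label $q$ with $-\delta<y(q)<0$ and $r_nq=q$. By (3.4), Lemma 3.7 (1) applies at step $n'$. So $r_{n'}$ sends the label of the apex to some $q+e_j^{(n')}$. The remaining steps subtract some of the vectors $e_{i_m}^{(m)}$ with $n'\le m<n$. Therefore $p$ differs from $p(w)$ by at most $2\Lambda$ at the apex. It differs from $p(w)$ by at most $\Lambda$ at the other endpoint of the base. ∎

Call *node* a site of depth at most $2\delta$. By Paragraph 3.2, a node is never an apex, and two nodes are never adjacent. So each face has a positive vertex and a negative vertex which are not nodes. Let $p_+$ and $p_-$ be the values of $p$ at these vertices. By Lemma 4.2, they only depend on the face.

### 4.2. Interpolation along the corridors

Orient each corridor with the positive sites on its left. If a node is the front of a face, it is the rear of the next one, and conversely. The faces of the corridor which contain a node thus come in consecutive pairs. There are infinitely many such pairs in both directions, by Corollary 3.5.

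When the front of a face is a node, its state satisfies $s\le2\delta$. It therefore belongs to $Y_{n'}$, by (3.4). Lemma 3.4 shows that two successive pairs are separated by a number
$$L\ge\underline u-2\ge\underline u/3$$
of faces without nodes.

We define a function $\mu$ on each face. On a face containing a node $v$, it is the constant $p(v)$. Between two successive pairs, with nodes $v$ and $v'$, number the faces by $h=0,\dots,L-1$ and set
$$\mu=p(v)+\frac{h+\rho}L\big(p(v')-p(v)\big),\qquad\rho=\frac{\lambda_f}{\lambda_f+\lambda_r}.$$
Here $\lambda_f$ and $\lambda_r$ are the barycentric coordinates attached to the front and to the rear. Thus $\rho=0$ on the entrance edge and $\rho=1$ on the exit edge.

The function $\rho$ is singular only at the apex, where $|F|\ge4\underline a$ by (3.6). As $8\delta<2\underline a$, the set $\{|F|\le8\delta\}$ stays at a fixed distance from the apex. So $|\nabla\rho|\le C$ on this set.

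The values $p_\pm$ are the same on these $L$ faces. Each of them is taken by $p$ at a neighbor of $v$, and at a neighbor of $v'$. By Lemma 4.2, both $p(v)$ and $p(v')$ are within $3\Lambda$ of $p_\pm$. Hence, on the part of any face where $|F|\le8\delta$,
$$|\mu-p_\pm|\le3\Lambda,\qquad|\nabla\mu|\le C\Lambda/\underline u. \tag{4.3}$$

### 4.3. The test functions

*Proof of Proposition 4.1.* Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,7\delta]$ and to $1$ on $[8\delta,\infty)$, with $|\chi'|\le C/\delta$ and $|\chi''|\le C/\delta^2$. On each face, define
$$U=\mu+(p_+-\mu)\chi(F)+(p_--\mu)\chi(-F),$$
$$\phi=(p_+-\mu)\chi'(F)-(p_--\mu)\chi'(-F).$$
Where $\pm F\ge8\delta$, and in particular near the apex, this means $U=p_\pm$ and $\phi=0$. So both functions are smooth on each face, and
$$\tau:=\nabla U-\phi\nabla F=\big(1-\chi(F)-\chi(-F)\big)\nabla\mu .$$
The required bounds on $\tau$, $\phi$ and $\nabla\phi$ hold inside the faces, by (4.2) and (4.3).

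We have to check that $U$ and $\phi$ are continuous across the edges. There are three cases.

*A mixed edge without nodes.* The values $p_\pm$ and the restrictions of $\mu$ agree on both sides, by construction.

*A non-mixed edge without nodes.* Lemma 3.2 gives $|F|\ge8\delta$ on the edge. On both sides, $\phi$ vanishes and $U$ is the common value of $p$ at the endpoints.

*An edge $[v,w]$ where $v$ is a node.* Assume for instance that $w$ is positive. The third vertices $w_1,w_2$ of the two adjacent faces are then negative. On both faces, $\mu=p(v)$ and $p_+=p(w)$. Only the values $p_-=p(w_1)$ and $p_-=p(w_2)$ could differ. If $v$ is negative with depth larger than $\delta$, they are both equal to $p(v)$, by Lemma 4.2. Otherwise, Lemma 3.2 and (3.6) give $F\ge-2\pi\delta>-7\delta$ on the edge. Then $\chi(-F)$ and $\chi'(-F)$ vanish there, and $p_-$ plays no role.

It follows that $U$ and $\phi$ are Lipschitz on $P_z$, uniformly in $z$. They are measurable on $\mathbb R^3$.

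The translation by $q_0\in\mathbb Z^3$ sends the site of $P_z$ with label $q$ to the site of $P_{z+b\cdot q_0}$ with label $q-q_0$, which has the same height. It therefore adds $\hat\xi\cdot q_0$ to $p$, $\mu$ and $U$, and it preserves $\phi$. So $\phi$ and $f(x)=U(x)-\hat\xi\cdot x$ are defined on $\mathbb T^3$. The function $f$ is bounded, since $r_nq-q$ and $v_q+q$ are bounded on labels. Thus $f,\phi\in\mathcal L$. Finally, $\nabla U=\xi+\nabla f$, so $\tau$ is the field in the statement. ∎

## 5. Values of the exponents

*Proof of Theorem 1.5.* The case $\alpha=1/3$ is (1.4). Otherwise, let $\theta=1-3\alpha/2\in(1/2,1)$. For a product $M$ of matrices $S_i$, set
$$\Phi(M)=\log\|M^{-1}\|-\theta\log\|M\|.$$
It suffices to construct an expansion of bounded type along which $\Phi(M_n)$ is bounded. Indeed, we then have $\sigma_2=\|M_n^{-1}\|/\|M_n\|\asymp\sigma_1^{\theta-1}$, and (1.3) gives $D_\nu^+\asymp\nu^{2(1-\theta)/3}=\nu^\alpha$ and $\det D_\nu\asymp\nu^{2/3}$. We will show that $\Phi$ can always be decreased, or increased, by appending a word of bounded length.

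The matrix $T=S_1S_2S_3$ has positive entries, and its eigenvalues were computed before (1.4). The entries of $T^N$ are therefore at least $c\beta^{3N}$, while $\|T^{-N}\|\le C\beta^{3N/2}$. As $M$ is nonnegative,
$$\Phi(MT^N)\le\Phi(M)-3N(\theta-\tfrac12)\log\beta+C. \tag{5.1}$$

Let $\mathcal V$ be the set of products of at most two matrices $S_i$. For $x\ne0$, the vectors $V^{-1}x$ with $V\in\mathcal V$ span $\mathbb R^3$. To see this, choose $i$ with $x_i\ne0$. Then $(I-S_i^{-1})x=x_i(\mathbf 1-e_i)$, and applying $I-S_j^{-1}$ to this vector gives $x_i(\mathbf 1-e_j)$ for $j\ne i$.

By compactness, there is $c>0$ such that any unit vectors $x,x'$ satisfy $|x'\cdot V^{-1}x|\ge c$ for some $V\in\mathcal V$. Applying this to top singular vectors, we find $V\in\mathcal V$ with
$$\|S_1^{-N}V^{-1}M^{-1}\|\ge c\,\|S_1^{-N}\|\,\|M^{-1}\|.$$
Since $\|S_1^{\pm N}\|\asymp N$, it follows that
$$\Phi(MVS_1^N)\ge\Phi(M)+(1-\theta)\log N-C. \tag{5.2}$$

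Fix $N$ so large that (5.1) decreases $\Phi$ by at least $1$, and (5.2) increases it by at least $1$. Starting from the identity, append $T^N$ when $\Phi\ge0$, and a suitable $VS_1^N$ when $\Phi<0$. Each letter changes $\Phi$ by a bounded amount, so $\Phi(M_n)$ stays bounded. The number of consecutive moves of the second kind is then bounded, so the word $123$ occurs with bounded gaps. By Lemma 3.1, this sequence is the expansion of a triangle, which has bounded type. ∎

*Proof of Theorem 1.6.* By the ergodic theorem, almost surely each letter has a positive frequency. The sequence is then an expansion, by Lemma 3.1, and $g_n=o(n)$.

Some complete word also has positive frequency. By (3.5), $|u^{(m)}|_1$ at least triples along each of its occurrences, so $\gamma_1>0$. Almost surely, $\log\sigma_j=n\gamma_j+o(n)$ for $j=1,2,3$. Thus (1.3) reads
$$\log\nu=-3n\gamma_1+o(n),\qquad\log D_\nu^+=2n\gamma_2+o(n),\qquad\log D_\nu^-=2n\gamma_3+o(n).$$
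As $\gamma_1+\gamma_2+\gamma_3=0$, the three formulas follow. ∎

## 6. When the algorithm stops

In this case, the flow has an exact first integral with nonzero average slope, and no interpolation is needed.

*Proof of Theorem 1.4.* Assume that the algorithm stops at $b^{(n)}$. Then $a_j^{(n)}\le\omega_n/2$ for all $j$, and equality is excluded by rational independence. Choose $\varepsilon>0$ with
$$\varepsilon<a_j^{(n)}<\omega_n/2-\varepsilon\qquad\text{for all } j.$$
The integer vector $\eta=M_n\mathbf 1$ satisfies $\eta\cdot e_j^{(n)}=1$ for all $j$. It is not proportional to $b$, so $\xi=\sum\eta_jk_j$ is nonzero. For a site $v$ with label $q$, define
$$p(v)=-\eta\cdot r_nq+\begin{cases}1&\text{if } y(r_nq)>\omega_n/2,\\ -1&\text{if } y(r_nq)<-\omega_n/2,\\ 0&\text{otherwise.}\end{cases}$$

This function has two properties. First, it takes the same value at adjacent sites of the same sign. This is clear for a collapsed edge. In the second case of Lemma 3.6, it follows from the inequalities
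$$y(q)<a_j^{(n)}<\omega_n/2<b_j^{(n)}<y(q+e_j^{(n)}).$$
Second, if a site has depth less than $\varepsilon$, then $p$ takes the same value at its three neighbors of opposite sign. This follows from Lemma 3.7, as the three values of $y$ given there lie on the same side of $\omega_n/2$.

On each face, let $p_\pm$ be the value of $p$ at the vertices of sign $\pm$. Take a smooth function $\chi$ equal to $0$ on $(-\infty,-\varepsilon]$ and to $1$ on $[\varepsilon,\infty)$, and set
$$U=p_-+(p_+-p_-)\chi(F),\qquad\phi=(p_+-p_-)\chi'(F).$$
These functions are continuous across mixed edges. Consider a non-mixed edge. If one of its endpoints has depth less than $\varepsilon$, the two adjacent faces have the same $p_\pm$, by the second property. Otherwise $|F|\ge4\varepsilon$ on the edge, by Lemma 3.2. Then, on both sides, $\phi=0$ and $U$ is the value of $p$ at the endpoints.

As in Paragraph 4.3, the functions $\phi$ and $f(x)=U(x)-\eta\cdot x$ belong to $\mathcal L$. They do not depend on $\nu$, and $\tau=\xi+\nabla f-\phi\nabla F$ vanishes. Lemma 2.1 gives $D_\nu(\xi)\le C\nu$ and $|\xi|^4\le C\nu D_\nu(J\xi)$. Together with (1.1), this proves the theorem. ∎

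## References

[AHS] A. Avila, P. Hubert, A. Skripchenko, *Diffusion for chaotic plane sections of 3-periodic surfaces*, Invent. Math. 206 (2016), 109–146.

[AR] P. Arnoux, G. Rauzy, *Représentation géométrique de suites de complexité 2n+1*, Bull. Soc. Math. France 119 (1991).

[AS] P. Arnoux, Š. Starosta, *The Rauzy gasket*, in Further Developments in Fractals and Related Fields, Birkhäuser, 2013.

[BDFI] P. Baird-Smith, D. Davis, E. Fromm, S. Iyer, *Tiling billiards on triangle tilings, and interval exchange transformations*, arXiv, 2018.

[BJJP] V. Berthé, D. Jamet, T. Jolivet, X. Provençal, *Critical connectedness of thin arithmetical discrete planes*, arXiv:1312.7820.

[Ch] S. Childress, *Alpha-effect in flux ropes and sheets*, Phys. Earth Planet. Inter. 20 (1979).

[DD] R. De Leo, I. Dynnikov, *Geometry of plane sections of the infinite regular skew polyhedron {4,6|4}*, Geom. Dedicata 138 (2009).

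[DMN] I. Dynnikov, A. Maltsev, S. Novikov, *Geometry of quasi-periodic functions on the plane*, Russian Math. Surveys 77 (2022), 1061–1085.

[FP1] A. Fannjiang, G. Papanicolaou, *Convection enhanced diffusion for periodic flows*, SIAM J. Appl. Math. 54 (1994), 333–408.

[FP2] A. Fannjiang, G. Papanicolaou, *Convection-enhanced diffusion for random flows*, J. Stat. Phys. 88 (1997), 1033–1076.

[HP] P. Hubert, O. Paris-Romaskevich, *Triangle tiling billiards and the exceptional family of their escaping trajectories: circumcenters and Rauzy gasket*, arXiv:1804.00181.

[Is] M. Isichenko, *Percolation, statistical topography, and transport in random media*, Rev. Modern Phys. 64 (1992).

[JKO] V. Jikov, S. Kozlov, O. Oleinik, *Homogenization of Differential Operators and Integral Functionals*, Springer, 1994.

[JT] D. Jamet, J.-L. Toutant, *Minimal arithmetic thickness connecting discrete planes*, Discrete Appl. Math. 157 (2009).

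[Ko] L. Koralov, *Random perturbations of 2-dimensional Hamiltonian flows*, Probab. Theory Related Fields 129 (2004).

[MN] R. Meester, T. Nowicki, *Infinite clusters and critical values in two-dimensional circle percolation*, Israel J. Math. 68 (1989).

[Os] H. Osada, *Homogenization of diffusion processes with random stationary coefficients*, in Lecture Notes in Math. 1021, Springer, 1983.

[PR] O. Paris-Romaskevich, *Trees and flowers on a billiard table*, arXiv:1907.01178.
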